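# Thick subcategories and periodicity in complex and real motivic homotopy theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the thick tensor ideals of finite cellular $p$-complete motivic spectra over $\mathbb C$ at every prime, and over $\mathbb R$ at the prime $2$. We prove a periodicity theorem in both categories. We also determine exactly which finite real motivic spectra admit a lift of a $v_n$-self-map. In particular, the spectra $\mathcal A_1^{\mathbb R}$ of Bhattacharya, Guillou and Li admit no lift of a $v_2$-self-map.

## 1. Introduction

Hopkins and Smith [HS] classified finite $p$-local spectra by their type and proved that they carry periodic self-maps. We prove motivic counterparts of both theorems.

Throughout, either $k=\mathbb C$ and $p$ is any prime, or $k=\mathbb R$ and $p=2$. Let $\mathcal K_k$ be the thick subcategory of $p$-complete $k$-motivic spectra generated by the spheres $S^{s,w}$. Write $\langle X\rangle$ for the thick tensor ideal generated by $X$.

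### Previous results

In the equivariant setting, Burklund, Hausmann, Levy and Meier [BHLM] have proved both theorems for all finite groups, following work of Balmer–Sanders [BSa] and others.

The motivic results have been partial. Joachimi [Jo] constructed families of thick ideals. Andrews [An], Gheorghe [Gh] and Krause [Kr] found exotic periodicities over $\mathbb C$, and Krause constructed exotic self-maps systematically from vanishing lines. Self-maps of particular complexes appear in [St, Mo] over $\mathbb C$ and in [BGL1, BGL2] over $\mathbb R$.

For comodules over the mod $2$ dual Steenrod algebra, Palmieri [P1] proved nilpotence and periodicity theorems, and Litterell [Li] classified the thick subcategories. At $p=2$ this describes one stratum of our answer. Palmieri [P2] has recently proved odd-primary nilpotence and $F$-isomorphism theorems. We give an independent proof of the detection statement that we need.

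To my knowledge, the thick ideals of $\mathcal K_k$ were not known for any $k$ or $p$.

### The type of a motivic spectrum

Fix an uncountable algebraically closed field $\Omega$ of characteristic $p$. For $X\in\mathcal K_k$, the object $X_{\mathbb C}/\tau$ corresponds to a perfect complex $\bar X$ on the moduli stack $\mathcal M$ of formal groups over $\mathbb Z_p$. Automorphisms of a formal group act on the corresponding fibre of $\bar X$. We attach five invariants to $X$.

* $r(X)$ is the type of the real realization $X(\mathbb R)$. Put $r(X)=\infty$ if this realization vanishes or if $k=\mathbb C$.
* $c(X)\le\infty$ is the type of the complex realization $X(\mathbb C)$.
* $a(X)$ is the least height at which the fibre of $\bar X$ is nonzero.
* For $i\ge1$, the automorphism group of the formal group of height $(p-1)i$ over $\Omega$ has one conjugacy class of subgroups $C_p$. Let $e(X)$ be the least $i$ for which the fibre of $\bar X$ is not perfect over $\Omega[C_p]$.

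The fifth invariant lives at infinite height. Let $U$ be the group scheme over $\mathbb F_p$ of series $y+\sum_{i\ge1}t_iy^{p^i}$. Then $\mathbb G=U\rtimes\mathbb G_m$ is the automorphism group of $\widehat{\mathbb G}_a$. Put
$$\mathbb A=\varprojlim_{\rm Frob}\mathbb G_{a(h)}=\operatorname{Spec}\Omega[s^{1/p^\infty}]/(s^p),\qquad V=\operatorname{Hom}(\mathbb A,U_\Omega).$$
An element of $V$ is a series $\varphi_s(y)=y+\sum t_i(s)y^{p^i}$ with $\varphi_{s+s'}=\varphi_s\circ\varphi_{s'}$. Examples are the trivial homomorphism $\mathsf o$ and
$$\mathsf w_i:\ y\mapsto y+sy^{p^i}\qquad(i\ge1).$$

Call $Z\subseteq V$ *admissible* if it is stable under conjugation by $\mathbb G(\Omega)$ and rescaling of $s$, and is defined by finitely many polynomial equations over $\mathbb F_p$ in the coefficients of the $t_i(s)$.

The group algebra of $\mathbb G_{a(h)}$ is $\Omega[u_0,\dots,u_{h-1}]/(u_j^p)$. The operator $u=u_{h-1}$, which is dual to $s$, acts on representations of $\mathbb A$ independently of $h$.

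* $Z(X)$ is the set of $\varphi\in V$ for which $\varphi^*\bar X$ is not perfect over $\Omega[u]/(u^p)$.

### Results

**Theorem A (thick subcategory theorem).** *Let $X,Y\in\mathcal K_k$ be nonzero. Then $Y\in\langle X\rangle$ if and only if*
$$r(Y)\ge r(X),\quad c(Y)\ge c(X),\quad a(Y)\ge a(X),\quad e(Y)\ge e(X),\quad Z(Y)\subseteq Z(X).$$
*A tuple $(r,c,a,e,Z)$, with $r=\infty$ if $k=\mathbb C$, is realized by a nonzero object if and only if $a\geq 0$ and $e\geq 1$ are finite, $Z$ is admissible, and*
$$a\le c,\qquad a\le(p-1)e,\qquad \mathsf w_e\in Z,\qquad c\le r+1,\qquad e\le r+1.\tag{1}$$

Every thick ideal is a directed union of ideals $\langle X\rangle$, so this classifies them all. The inequality $c\le r+1$ comes from equivariant homotopy theory. The inequality $e\le r+1$ is a new fixed point theorem, relating real points to exotic periodicity over $\mathbb C$.

Call $f:\Sigma^{s,w}X\to X$, with $s$ and $w$ even, *central* if $f\otimes1-1\otimes f$ is a nilpotent self-map of $X\otimes X$. Powers of classical $v_n$-self-maps have this property.

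**Theorem B (periodicity theorem).** *Let $X\in\mathcal K_k$ be killed by a power of $p$, and suppose $X\notin\langle Y\rangle$. Then $X$ has a central self-map that is not nilpotent but becomes nilpotent on $X\otimes Y$.*

Classically, with $X$ of type $n$ and $Y$ of type $n+1$, this statement is the Hopkins–Smith periodicity theorem.

**Theorem C.** *Let $X\in\mathcal K_k$ have $c(X)=n$, where $1\le n<\infty$. Then $X$ has a self-map whose complex realization is a $v_n$-self-map if and only if $r(X)\ge n$.*

The spectra $\mathcal A_1^{\mathbb R}[\bar v]$ of [BGL2] have $c=2$ and $r=1$. That paper asks whether the $v_2$-self-map of $A_1$ lifts to them. By Theorem C, no power of it lifts, in any weight.

Our results concern cellular spectra only, and we do not determine minimal periods.

## 2. Background

### Tensor-triangular geometry

Our small tensor categories are rigid and idempotent complete. Write $\operatorname{Spc}$ for the Balmer spectrum. Write $x\rightsquigarrow y$ if every support containing $x$ contains $y$.

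**(T1)** We have $Y\in\langle X\rangle$ if and only if $\operatorname{supp}Y\subseteq\operatorname{supp}X$. The supports of objects are exactly the constructible subsets closed under specialization [B1]. The functor $\operatorname{Spc}$ takes filtered colimits to limits [Ga].

**(T2)** A tensor functor *detects nilpotence* if every map it kills is $\otimes$-nilpotent. Such a functor is surjective on $\operatorname{Spc}$ [B3]. By duality it also detects nilpotence of self-maps.

**(T3)** For a map $f$, the objects $Y$ with $f^{\otimes n}\otimes Y=0$ for some $n$ form a thick ideal. For a graded self-map $g$ of $X$, the objects $Y$ with $g\otimes Y$ nilpotent also form a thick ideal. If this ideal contains $X$, then $g$ is nilpotent. For a graded endomorphism $\theta$ of $\mathbf 1$, we have $\theta^2\otimes\operatorname{cone}\theta=0$.

### Idempotents

An idempotent of $\mathbb F_p[\Sigma_N]$ lifts to $\mathbb Z_p[\Sigma_N]$. It therefore defines a summand of $X^{\otimes N}$, compatibly with all the tensor functors below. We use two such constructions. Their use for separating primes follows J. Smith and Kuhn–Lloyd [KL].

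* Smith's construction $\mathrm{Sm}_m$ is nonzero on a vector space exactly when its dimension is at least $m$ [Ra, Appendix C].
* For $\dim W=n$, the Steinberg module $\mathrm{St}_h(W)$ is the tilting module of highest weight $(p^h-1)(n-1,\dots,1,0)$. This partition is $p$-regular, so $\mathrm{St}_h(W)$ is cut out of a tensor power of $W$ by an idempotent [Ma]. The rank $n$ will be clear from context.

The module $\mathrm{St}_h(W)$ is projective over the $h$-th Frobenius kernel of $GL(W)$ [Ja, II.10]. Hence it is free over $\Omega[u]/(u^p)$ for every nontrivial homomorphism $\mathbb G_{a(h)}\to GL(W)$. Also, $\mathrm{St}_1(\mathbb F_p^n)$ is projective over $GL_n(\mathbb F_p)$.

### Motivic input

Let $\mathcal F$ be the category of finite $p$-complete spectra. Its primes are given by the Morava $K$-theories $K(n)$, for $0\le n\le\infty$ [HS]. The *Chow degree* of $(s,w)$ is $s-2w$.

Over $\mathbb C$ we use the following consequences of [GWX, Ps].

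* Realization induces $\mathcal K_{\mathbb C}[\tau^{-1}]\simeq\mathcal F$, and $\pi_{s,w}\mathbf 1=0$ for $s<0$.
* The object $A_0=\mathbf 1/\tau$ is a commutative algebra. The category $\operatorname{Perf}(A_0)$ is tensor equivalent to the thick subcategory of $D(\mathcal M)$ generated by the line bundles $\omega^i$. These are the images of the spheres $S^{2w,w}$.
* We have $\pi_{**}MGL=(MU_*\otimes\mathbb Z_p)[\tau]$. If $MGL_{**}X$ is free on classes of Chow degree zero, then $\bar X$ is the comodule $MU_*X(\mathbb C)$.
* The synthetic analogue of a generalized Moore spectrum of type $n$ is finite and has $a=c=n$.

Let $A_n$ be the commutative algebra corresponding to $BP_*/(p,v_1,\dots,v_{n-1})$. Then $A_{n+1}=A_n/v_n$, where $v_0=p$, and
$$\mathcal L:=\operatorname{colim}_n\operatorname{Perf}(A_n)=D^b(\operatorname{rep}\mathbb G).$$

Over $\mathbb R$, base change identifies $\mathcal K_{\mathbb C}$ with $\operatorname{Perf}(\mathbf 1/\rho)$ [BSh]. So the $A_n$ are also commutative algebras in $\mathcal K_{\mathbb R}$.

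Real realization induces $\mathcal K_{\mathbb R}[\rho^{-1}]\simeq\mathcal F$. Indeed, Bachmann's theorem [Ba] gives an equivalence on mapping spectra modulo $2$. These mapping spectra are $2$-complete, because the vanishing of negative stems over $\mathbb C$ makes multiplication by $\rho$ bijective on $\pi_{s,w}\mathbf 1$ for $s<0$.

Finally, put $\mathbf P_n=(\mathbb P^{n-1}_+)^\vee$. The vector bundle $W_n=\bar{\mathbf P}_n$ has fibre $\Omega[y]/(y^n)$, the truncated ring of functions on the formal group.

## 3. Nilpotence over unipotent groups

Call a group scheme *elementary* if it embeds in some $\mathbb G_a^n$. The following proof extends the method of Serre, Quillen–Venkov, Suslin–Friedlander–Bendel [SFB] and Bendel [Be] to groups of positive dimension.

**Theorem 3.1.** *Let $G$ be a unipotent group scheme of finite type over $\Omega$. A map in $D^b(\operatorname{rep}G)$ is $\otimes$-nilpotent if its restriction to every elementary closed subgroup is.*

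*Proof.* By duality, take the map to be $f:\mathbf 1\to X$. By Noetherian induction, we may assume that $f$ is $\otimes$-nilpotent on all proper closed subgroups but not on $G$. We must show that $G$ is elementary. Let $\mathcal N$ be the proper thick ideal of objects on which $f$ is $\otimes$-nilpotent.

Put $M=\operatorname{Hom}(G,\mathbb G_a)=H^1(G)$, with Frobenius $F$. We may assume $M\ne0$, since otherwise $G$ is trivial. We use the Frobenius-semilinear Steenrod operations on $H^*(G)$, as in [SFB, §1]. For $m\in M$, put $b(m)=m$ if $p=2$, and $b(m)=\beta P^0m\in H^2(G)$ if $p$ is odd. The total operation sends $b(m)$ to $b(Fm)+b(m)^p$.

Let $S$ be the symmetric algebra on the symbols $b(m)$, which are linear in $m$ for $p=2$ and $p$-semilinear otherwise. Let $J=\ker(S\to H^*(G))$. Write
$$K(m_1,\dots,m_j)=\bigotimes_i\operatorname{cone}b(m_i).$$
The ideal generated by this object depends only on the span of the $m_i$.

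**Step 1. If $m\ne0$, then $K(m,Fm,\dots,F^{j-1}m)\in\mathcal N$ for some $j$.**

Let $T_j\subset\Omega[t]$ be the $\mathbb G_a$-module of polynomials of degree less than $q=p^j$. Let $\xi:(T_j/\Omega)[-1]\to\mathbf 1$ be the fibre of the unit $\eta_j:\mathbf 1\to T_j$.

Tensor $T_j$ with the reduced cobar resolution of $\Omega$ over $\Omega[t^q]$. Since $T_j\otimes\Omega[t^q]\cong\Omega[t]$, this is a graded injective resolution of $T_j$. Its $q$-th term lies in degrees at least $q^2$. But $(T_j/\Omega)^{\otimes q}\otimes T_j$ lies in degrees at most $q^2-1$. Hence
$$\xi^{\otimes q}\otimes T_j=0.$$

Now pull back along $m$. Some $f^{\otimes n}$ vanishes on $\ker m$. By Shapiro's lemma, it is killed by the unit $\mathbf 1\to\mathcal O(G/\ker m)$. The unit of $\Omega[t]$ factors through this one, because $\Omega[t]$ is injective over the image of $m$. Thus $f^{\otimes n}\otimes\eta_j=0$ for some $j$. So $f^{\otimes n}$ factors through $X^{\otimes n}\otimes\xi$, and therefore $T_j\in\mathcal N$.

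The module $T_j$ is the tensor product of the Frobenius twists $T_1^{(s)}$ for $0\le s<j$. Up to shift, the cone of $b(t)$ is $T_1$ if $p=2$, and is the complex $d/dt:T_1\to T_1$ if $p$ is odd. This proves Step 1.

**Step 2. A point of the zero set of $J$.**

Choose a maximal subspace $M_0\subseteq M$ such that no $K(m_1,\dots,m_j)$ with all $m_i\in M_0$ lies in $\mathcal N$. By Step 1, $M_0$ contains no nonzero $F$-stable subspace.

Choose a sequence spanning $M_0$, and let $K_i$ be the Koszul object on its first $i$ terms. The $S$-module
$$\Lambda_i=\operatorname{colim}_n\operatorname{Hom}^*(K_i,K_i\otimes X^{\otimes n})$$
has countable dimension. The class $1_i$ of the identity is nonzero, and its annihilator increases with $i$. For $m\notin M_0$, maximality gives $K_i\otimes K(m)\in\mathcal N$ for large $i$. Then $b(m)$ acts bijectively on $\Lambda_i$.

Suppose $m$ and $m'$ are independent modulo $M_0$, and put $x=b(m)$, $x'=b(m')$. For some $i$, uncountably many of the elements $x-\gamma x'$, with $\gamma\in\Omega$, act bijectively on $\Lambda_i$. The vectors $(x-\gamma x')^{-1}1_i$ are linearly dependent (Amitsur's trick). So a nonzero homogeneous polynomial in $x,x'$ kills $1_i$, and hence all later $1_{i'}$. But its linear factors act bijectively on $\Lambda_{i'}$ for large $i'$, a contradiction.

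Thus $M_0=\ker\lambda$ for a nonzero linear form $\lambda$. Moreover, $J$ lies in the ideal generated by $b(M_0)$. Otherwise, for $m\notin M_0$ and large $i$, the class $b(m)$ would act both nilpotently and bijectively on $\Lambda_i$.

Regard $\mu\in M^*$ as a point of $\operatorname{Spec}S$, by sending $b(m)$ to $\mu(m)$ if $p=2$ and to $\mu(m)^p$ otherwise. We have shown that $\lambda$ lies in the zero set $\mathcal Z\subseteq M^*$ of $J$.

**Step 3. $J=0$.**

Put $(\sigma\mu)(m)=\mu(Fm)^{1/p}$. Since $J$ is stable under the total Steenrod operation, $\mu\in\mathcal Z$ implies $\mu+\sigma\mu\in\mathcal Z$. The set $\mathcal Z$ is a closed cone and $\sigma$ is $p^{-1}$-semilinear. So $\mathcal Z$ is stable under all operators $\gamma+\gamma'\sigma$ with $\gamma,\gamma'\in\Omega$.

Every element of the skew polynomial ring $\Omega[\sigma]$ is a product of such operators. Hence $\Omega[\sigma]\lambda\subseteq\mathcal Z$. By Step 1, this linear subspace separates the points of $M$. It therefore surjects onto the dual of each finite-dimensional subspace of $M$. So $J=0$.

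**Step 4. $G$ is elementary.**

Let $\Phi=\bigcap_{m\in M}\ker m$. The quotient $E=G/\Phi$ is elementary, so it is a product of groups $\mathbb G_a$, $\mathbb G_{a(h)}$ and $\mathbb Z/p$ [DG, IV.3]. Thus $H^*(E)$ is $S$ for $p=2$ and $\Lambda^*(M)\otimes S$ for odd $p$ [Ja, I.4].

Suppose $\Phi\neq1$. Then $H^1(\Phi)^E\ne0$ by unipotence. The five-term exact sequence gives a nonzero class $z\in H^2(E)$ that vanishes on $G$. For $p=2$ this contradicts Step 3.

For odd $p$, write $z=\sum_{i<j}c_{ij}m_im_j+b(m)$, with the $m_i$ independent and $(c_{ij})$ alternating. By Step 3 this matrix is nonzero. Put $m_i'=\sum_jc_{ij}m_j$. The Cartan formula gives
$$\beta P^1\beta P^0z=\pm\sum_i b(m_i)^p\,b(Fm_i')\in J=0.$$
So all $Fm_i'$ vanish. The $m_i'$ span a space of dimension at least two. This is impossible, since $\ker F\cap M_0=0$ and $M_0$ has codimension one. ∎

## 4. Infinite height

Over a field, the points of $U$ are units of a skew power series ring in Frobenius. This ring is a domain, so $g^p=1$ implies $g=1$. Hence each $t_i$ is nilpotent on the subscheme $\{g^p=1\}$.

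Choose $h_1\le h_2\le\cdots$ with $t_i^{p^{h_i}}=0$ on that subscheme. These equations define a normal subgroup $D\subset U$. Let $U_N$ and $D_N$ be the quotients with coordinates $t_1,\dots,t_N$. Each $D_N$ is a finite infinitesimal group scheme.

**Proposition 4.1.** *Restriction $\mathcal L\to D^b(\operatorname{rep}D)$ detects nilpotence.*

*Proof.* Suppose $f$ vanishes on $D$. For large $N$, it is inflated from $U_N\rtimes\mathbb G_m$ and vanishes on $D_N$. For large $N'$, the equations $t_i^{p^{h_i}}=0$ with $i\le N$ already hold on $\{g^p=1\}\subset U_{N'}$. So every elementary subgroup of $(U_{N'})_\Omega$ maps into $(D_N)_\Omega$. Apply Theorem 3.1, noting that forgetting the grading and extending scalars are faithful. ∎

Let $R=H^{\rm ev}(D;\mathbb F_p)$. We apply two known theorems to the $D_N$ and pass to the limit.

First, $\operatorname{Spc}D^b(\operatorname{rep}D)$ is the homogeneous spectrum of $R$, with the usual cohomological supports [B2, BIKP].

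Second, [SFB, Theorem 5.2 and Corollary 6.8] gives a natural bijection $V\cong\operatorname{Hom}(R,\Omega)$. It respects zero sets of finitely many equations over $\mathbb F_p$. It identifies the support of $M\in\mathcal L$ with the set $Z(M)$ defined as in the introduction.

Thus $Z(M)$ is admissible. By Proposition 4.1 and (T2), every prime of $\mathcal L$ has the form $\{M:\varphi\notin Z(M)\}$. We denote this prime by $\varphi$ as well.

**Lemma 4.2.** *In an $\mathbb F_p$-linear tensor category, let $y_1,\dots,y_m$ be endomorphisms of $\mathbf 1$ of even degree $d$. Let $\psi:\mathbf 1[-pd]\to\mathbf 1^{\oplus m}$ have components $y_j^p$. Then $\mathrm{Sm}_m(\operatorname{cone}\psi)$ and $K=\bigotimes_j\operatorname{cone}y_j$ have the same support.*

*Proof.* Where some $y_j$ is invertible, $\operatorname{cone}\psi$ is a sum of $m-1$ units, and $\mathrm{Sm}_m$ kills it.

Conversely, $\psi\otimes K=0$. So $\iota:\mathbf 1^{\oplus m}\to\operatorname{cone}\psi$ becomes a split monomorphism after tensoring with $K$. The same then holds for $\iota^{\otimes N}$ and for its retract $\mathrm{Sm}_m(\iota)$. Since $\mathrm{Sm}_m(\mathbf 1^{\oplus m})$ is a nonzero sum of units, $K$ is a retract of $K\otimes\mathrm{Sm}_m(\operatorname{cone}\psi)$. ∎

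**Proposition 4.3.**

(a) *Every admissible set is $Z(M)$ for some $M\in\mathcal L$.*

(b) *Let $M_0\in\mathcal L$, and let $Z'\subsetneq Z(M_0)$ be nonempty and admissible. There are $M\in\mathcal L$ and a central self-map $f$ of $M$ with*
$$Z'\subseteq Z(\operatorname{cone}f)\subsetneq Z(M)=Z(M_0).$$

*Proof.* Let $y\in R$ be bihomogeneous, of cohomological degree $d$. Write the conjugation action of $U$ as
$$g\cdot y=y+\sum_l\alpha_l(g)z_l,$$
where the $\alpha_l\in\mathcal O(U/D)$ are linearly independent and vanish at the identity.

By Shapiro's lemma, $y^p$ corresponds to a map $\mathbf 1[-pd]\to\mathcal O(U/D)$; we suppress weight twists. This map factors as $\psi:\mathbf 1[-pd]\to P$ through a finite-dimensional graded submodule $P$ containing $1$ and the $\alpha_l^p$. Put $m=\dim P$.

The group $D$ acts trivially on $P$, and $\psi|_D$ is the function $g\mapsto g\cdot y^p$. In a basis extending $1$ and the $\alpha_l^p$, its components are $y^p$, the $z_l^p$, and zeros.

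(a) By Lemma 4.2, $Z(\mathrm{Sm}_m\operatorname{cone}\psi)$ is the largest $U$-stable subset on which $y$ vanishes. Tensor these objects over finitely many bihomogeneous equations for the given admissible set.

(b) Let $I\subsetneq I'$ be the ideals of $Z(M_0)$ and $Z'$ in $R$. By unipotence, some bihomogeneous $y\in I'\setminus I$ is invariant modulo $I$. Then $d>0$ and all $z_l$ lie in $I$.

Adjoin a variable $t$ in the bidegree of $y$. Let $\eta:\mathbf 1\to P$ be the inclusion of constants. In perfect modules over the commutative differential graded algebra $\mathbb F_p[t]$, inside the derived category of all representations, form
$$Q=M_0\otimes\mathrm{Sm}_m\operatorname{cone}(\psi-t^p\eta).$$

On $D$, the components of $\psi-t^p\eta$ are $(y-t)^p$, the $z_l^p$, and zeros. The $z_l$ are nilpotent on $M_0|_D$. By Lemma 4.2, $Q|_D$ and $M_0|_D\otimes\operatorname{cone}(t-y)$ generate the same thick ideal. They generate the same thick subcategory, since the unit generates the ambient category.

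The underlying complex of the second object is $M_0|_D$, and $t-y$ acts nilpotently on it. So the underlying complex $M$ of $Q$ has finite-dimensional total cohomology and lies in $\mathcal L$. Also $Z(M)=Z(M_0)$, and $t-y$ is nilpotent on $M|_D$.

It follows that the cone of $t$ on $M$ has support $Z(M_0)\cap\{y=0\}$. The map $t\otimes1-1\otimes t$ is nilpotent on $D$, hence nilpotent by Proposition 4.1. Take $f=t^2$. ∎

A homomorphism $\mathbb G_{a(1)}\to U_\Omega$ has the form $y\mapsto y+s\gamma(y)$, where $\gamma$ is an additive series without linear term. Conjugation by $g\in U(\Omega)$ replaces $\gamma$ by $\gamma\circ g^{-1}$. So the elements of $V$ that factor through $\mathbb G_{a(1)}$ are, up to conjugation and rescaling, exactly $\mathsf o$ and the $\mathsf w_i$. Letting the leading coefficient of $\gamma$ tend to zero shows that $\mathsf w_i\rightsquigarrow\mathsf w_{i+1}$. We call the remaining elements of $V$ *deep*.

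## 5. The points of the spectrum

For a commutative algebra $A\in\mathcal K_k$ and $M\in\operatorname{Perf}(A)$, let $|M|\in\mathcal K_k$ be the underlying object. Let $\pi:\operatorname{Spc}\operatorname{Perf}(A)\to\operatorname{Spc}\mathcal K_k$ be induced by base change.

**Lemma 5.1.**

(a) *We have $\pi(\operatorname{supp}M)=\operatorname{supp}|M|$. In particular, $\pi$ is a closed embedding if it is injective.*

(b) *For $A=A_n$, the map $\pi$ is injective, and $|-|$ preserves centrality of self-maps.*

*Proof.* (a) The bar resolution and compactness give $M\in\langle A\otimes|M|\rangle$. This proves one inclusion.

For the other, let $\mathcal P$ be a prime with $|M|\notin\mathcal P$. The functor $|-|$ carries the ideal generated by $A\otimes\mathcal P$ into $\mathcal P$. That ideal is radical, so it misses the multiplicative class $\{M^{\otimes j}\otimes X:X\notin\mathcal P\}$. Choose a prime containing the ideal and missing this class. It lies in $\operatorname{supp}M$ and maps to $\mathcal P$.

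(b) Give $\operatorname{Ind}\mathcal K_k$ the $t$-structure whose connective part is generated by the $S^{2w,w}$. It is compatible with tensor products. An object is coconnective when its homotopy vanishes in positive Chow degrees.

The algebra $A=A_n$ is coconnective, since its homotopy in Chow degree $j$ consists of groups $\operatorname{Ext}^{-j}$. The cofibre of $\mathbf 1\to A$ has finitely many cells, all of positive Chow degree. So $B=A\otimes A$ is connective and bounded, and multiplication identifies $\tau_{\le0}B$ with $A$. The Postnikov tower is therefore a finite filtration of the $B$-module $B$ whose layers $N_j$ are $A$-modules.

Consequently, $A\otimes|M|=B\otimes_AM$ is filtered with layers $N_j\otimes_AM$. By compactness it lies in $\langle M\rangle$. With (a), this gives $\pi^{-1}(\operatorname{supp}|M|)=\operatorname{supp}M$, so $\pi$ is injective.

Similarly, $|M|\otimes|M|$ has a natural finite filtration with layers $(M\otimes_AM)\otimes_AN_j$. This proves the assertion about centrality. ∎

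Let $\mathsf r_n$ and $\mathsf c_n$, for $0\le n\le\infty$, be the primes defined by $K(n)$-homology of the real and complex realizations. The points $\mathsf r_n$ occur only over $\mathbb R$. Let $\mathsf a_n$, for $0\le n<\infty$, be defined by the fibre of $\bar X$ at height $n$. Let $\mathsf e_i$ be defined by the fibre at height $(p-1)i$, viewed in the stable module category of $C_p$. We say that $\mathsf a_n$ has height $n$ and $\mathsf e_i$ has height $(p-1)i$.

**Proposition 5.2.** *The space $\operatorname{Spc}\mathcal K_k$ consists of the points $\mathsf r_n,\mathsf c_n,\mathsf a_n,\mathsf e_i$ and the closed subspace*
$$\mathcal S=\bigcap_n\operatorname{supp}A_n\cong\operatorname{Spc}\mathcal L.$$
*Base change embeds $\operatorname{Spc}\mathcal K_{\mathbb C}$ as a closed subspace of $\operatorname{Spc}\mathcal K_{\mathbb R}$.*

*Proof.* The complement of $\operatorname{supp}(\mathbf 1/\rho)$ consists of the $\mathsf r_n$. By Lemma 5.1(a), the other real primes come from $\mathcal K_{\mathbb C}$. There, the complement of $\operatorname{supp}A_0$ consists of the $\mathsf c_n$.

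The $\mathsf c_n$ remain distinct over $\mathbb R$, as constant finite spectra show. They also remain outside $\operatorname{supp}A_0$. Indeed, the homotopy of $A_0/\rho$ is bounded above in Chow degree, whereas $\tau$ has Chow degree $2$. So the complex realization of $A_0\in\mathcal K_{\mathbb R}$ vanishes. Lemma 5.1 and (T1) now give both embeddings.

It remains to find the primes of $\operatorname{Perf}(A_n)[v_n^{-1}]$. For $n=0$ this is the derived category of finite-dimensional graded $\mathbb Q_p$-vector spaces, which has one prime.

For $n\ge1$, let $\mathbb S$ be the profinite automorphism group of the height $n$ formal group over $\Omega$. Morava's change of rings theorem makes the functor to $\operatorname{colim}_N D^b(\Omega[\mathbb S/N])$ faithful.

The group $\mathbb S$ lies in a division algebra, so its elementary abelian $p$-subgroups have order at most $p$. Order $p$ occurs exactly when $p-1$ divides $n$. Such a subgroup makes the formal group a formal $\mathbb Z_p[\zeta_p]$-module. These modules are classified over $\Omega$ by their height [Ha], so the subgroup is unique up to conjugacy.

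Suppose $f$ vanishes on all these subgroups, and is inflated from $\mathbb S/N$ with $N$ torsion-free. By compactness, for small $N'\subseteq N$, every elementary abelian $p$-subgroup of $\mathbb S/N'$ maps into the image in $\mathbb S/N$ of an elementary abelian $p$-subgroup of $\mathbb S$. Apply Theorem 3.1 to a Sylow $p$-subgroup of $\mathbb S/N'$. It shows that $f$ is $\otimes$-nilpotent.

By (T2), the only primes are $\mathsf a_n$ and, if $n=(p-1)i$, the prime $\mathsf e_i$. ∎

## 6. Specializations over $\mathbb C$

**Proposition 6.1.** *Every point specializes to $\mathsf o$. We have $\mathsf c_n\rightsquigarrow\mathsf c_m$ for $m\ge n$, and*
$$\mathsf c_n\rightsquigarrow\mathsf a_n\rightsquigarrow\mathsf a_{n+1},\qquad \mathsf e_i\rightsquigarrow\mathsf a_{(p-1)i},\qquad \mathsf e_i\rightsquigarrow\mathsf e_{i+1},\qquad \mathsf e_i\rightsquigarrow\mathsf w_i.$$
*Every nonempty support contains $\mathsf e_i$ for all large $i$.*

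*Proof.* The relations among the $\mathsf c_n$ are classical. The motivic $K(n)$-homology of $X$ is finitely generated over $K(n)_*[\tau]$. If it vanishes modulo $\tau$, it vanishes by graded Nakayama. This gives $\mathsf c_n\rightsquigarrow\mathsf a_n$.

Perfect complexes have closed support, so $\mathsf a_n$ specializes to $\mathsf a_{n+1}$ and to $\mathsf o$. The zero complex is perfect, so $\mathsf e_i\rightsquigarrow\mathsf a_{(p-1)i}$ and $\varphi\rightsquigarrow\mathsf o$ for all $\varphi$. A support containing $\mathsf c_\infty$ contains some $\mathsf c_n$ with $n$ finite, and hence contains $\mathsf o$.

Write $\zeta=\zeta_p$. Specializing the universal typical formal $\mathbb Z_p[\zeta]$-module [Ha, §21] gives a homogeneous formal module over $\mathbb F_p[v,v']$, with $|v|=p^i-1$ and $|v'|=p^{i+1}-1$. The leading term of $\zeta(y)-y$ is $vy^{p^i}$, and it is $v'y^{p^{i+1}}$ modulo $v$.

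We use the following semicontinuity. Let $H$ be a finite flat group scheme over $\mathbb F_p[v]$ with unipotent fibres, acting on a perfect complex $M$. Suppose the fibre of $M$ at $v=0$ is perfect over the group algebra. Then $H^j(H,M)/v=0$ for large $j$, so these finitely generated modules are torsion. The generic fibre then has bounded group cohomology, and is perfect over its group algebra.

Taking $v'=1$ and $H=C_p$ gives $\mathsf e_i\rightsquigarrow\mathsf e_{i+1}$.

Next take $v'=0$, and let $H$ be the schematic closure of the generic subgroup $\langle\zeta\rangle$ in the automorphism scheme. Its coordinate ring is the graded ring of functions $\mathbb Z/p\to\mathbb F_p[v]$ generated by $v$ and the coefficients of $\zeta^j(y)$. So $H$ is finite flat of order $p$.

The coefficient $j\mapsto jv$ of $y^{p^i}$ is not divisible by $v$ in this ring, whose degree zero part consists of constants. The special fibre of $H$ is therefore a subgroup of $U$ of order $p$ on which $t_1=\dots=t_{i-1}=0$ and $t_i\neq0$. It is $\mathbb G_{a(1)}$, because $U(\Omega)$ is torsion-free. Thus $\mathsf e_i\rightsquigarrow\mathsf w_i$.

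Finally, $\bar X$ is pulled back from the stack of $N$-buds for some $N$. This holds because Ext groups between the $\omega^j$ are colimits of those on the stacks of buds. For $p^i>N$, our formal module has the additive $N$-bud, with trivial action of $\zeta$. So the fibre defining $\mathsf e_i$ is the fibre at $\mathsf o$ with trivial action. If $X\ne0$, this complex is nonzero and hence not perfect over $\Omega[C_p]$. ∎

The next lemma is the main step in excluding further specializations.

**Lemma 6.2.** *If $\varphi$ is deep, then $\mathsf e_1\not\rightsquigarrow\varphi$.*

*Proof.* Choose $n$ so that the image of $\varphi$ in $GL(W_n)$ is $G=\mathbb G_{a(h)}$ with $h\ge2$. Write the rank of $W=\mathrm{St}_h(W_n)$ as $pm$. Let $\mathrm{Gr}$ be the Grassmannian of $m$-planes in $W$, with tautological bundle $T$. Put
$$\mathcal E=\operatorname{End}(\mathrm{St}_hT),\qquad Q=R\Gamma(\mathrm{Gr},\mathcal E).$$
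Then $Q$ is a bounded complex of finite-dimensional representations of $GL_n$ over $\mathbb F_p$. It defines an object of $\operatorname{Perf}(A_1)$, since $W_n$ is filtered by powers of $\omega$.

An element of order $p$ fixes some $m$-plane $x\subset W$ pointwise. The composite $\Omega\to Q\to\mathcal E_x$ is a nonzero map of trivial $C_p$-modules. So $\Omega$ is a retract of $Q$ over $C_p$, and $\mathsf e_1\in\operatorname{supp}Q$.

On the other hand, $W$ is free over $G$. Its fixed subspace has dimension $pm/p^h<m$. So $G$ acts nontrivially on every $G$-stable $m$-plane.

We claim that $\mathcal E(\operatorname{Spec}B)$ is free over $\Omega[u]/(u^p)$ for each affine open $\operatorname{Spec}B\subset\mathrm{Gr}_\Omega$. Such an open is $G$-stable, since $G$ is infinitesimal. The module is finite projective over the subring $B^{p^h}$, on which $G$ acts trivially. By Nakayama's lemma, it suffices to check $u$-freeness on its closed fibres over this subring.

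Such a fibre is supported at one point $x\in\mathrm{Gr}_\Omega$. Filter it by powers of the ideal of the orbit $G/G_x$. The layers are induced from $G_x$-modules of the form $\mathcal E_x\otimes N$.

If $G_x\ne G$, then $G_x\subseteq\mathbb G_{a(h-1)}$, and every induced module is $u$-free. If $G_x=G$, then $G$ acts nontrivially on $T_x$. Its image acts projectively on $\mathcal E_x$, and $\mathcal E_x\otimes N$ is an iterated extension of copies of $\mathcal E_x$. So this module is $u$-free too.

This proves the claim. A finite Čech complex now shows that $\varphi\notin Z(Q)$. ∎

**Proposition 6.3.** *The closures of the points outside $\mathcal S$ in $\operatorname{Spc}\mathcal K_{\mathbb C}$ are*
$$\overline{\{\mathsf a_n\}}=\{\mathsf a_m:m\ge n\}\cup\{\mathsf o\},\qquad
\overline{\{\mathsf c_n\}}=\{\mathsf c_m,\mathsf a_m:m\ge n\}\cup\{\mathsf o\},$$
$$\overline{\{\mathsf e_i\}}=\{\mathsf e_j,\mathsf w_j:j\ge i\}\cup\overline{\{\mathsf a_{(p-1)i}\}}.$$

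*Proof.* Proposition 6.1 gives the inclusions $\supseteq$.

The complex realization of $\mathrm{St}_h(\mathbf P_m)$ has nonzero torsion-free homology. So its support contains $\mathsf c_0$. For suitable $m$ and $h$, it misses any given $\varphi\ne\mathsf o$. For $h=1$ and $m>p^i$, it misses $\mathsf e_i$; here we use the formal module over $\mathbb F_p$ with $v=1$ and $v'=0$. Together with the generalized Moore spectra and the $A_n$, these objects give the first two formulas.

The closure of $\mathsf e_i$ lies in $\operatorname{supp}A_{(p-1)i}$. It contains no deep point, by Lemma 6.2. For $i\ge2$, put $m=p^{i-1}+1$. Then $\zeta$ acts trivially on $W_m$, while $\mathsf w_{i-1}$ does not. So the support of $\mathrm{St}_1(\mathbf P_m)$ contains $\mathsf e_i$ and misses $\mathsf w_{i-1}$. ∎

## 7. Real points

In this section $k=\mathbb R$ and $p=2$. Tensor products of ordinary spectra are taken over the $2$-complete sphere.

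Complex conjugation acts on $X(\mathbb C)$, and $X(\mathbb R)$ is the geometric fixed point spectrum of the equivariant realization [HO]. For a ring spectrum $E$ with trivial action, the natural map
$$E^{tC_2}\otimes X(\mathbb R)\longrightarrow(E\otimes X(\mathbb C))^{tC_2}\tag{2}$$
is an equivalence on spheres, and hence on $\mathcal K_{\mathbb R}$. For Morava $E$-theory, $K(n-1)_*E_n^{tC_2}\ne0$ [AMS]. This recovers the known relations $\mathsf r_{n-1}\rightsquigarrow\mathsf c_n$, and hence $\mathsf r_\infty\rightsquigarrow\mathsf c_\infty$.

**Proposition 7.1.** *For $n\ge1$, we have $\mathsf r_{n-1}\rightsquigarrow\mathsf e_n$.*

*Proof.* We construct an auxiliary prime $\mathsf q$, show that $\mathsf r_{n-1}\rightsquigarrow\mathsf q$, and locate $\mathsf q$ in the list of Proposition 5.2.

**Construction.** Let $MUP$ be periodic complex bordism, tensored with the $2$-complete sphere. Let $E$ be its localization at the kernel of a map $\pi_0MUP\to\mathbb F_2$ classifying a formal group law of height $n$. Put $\mathbf e=\tau_{\ge0}E$.

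Apply the right adjoint of complex realization to $E$. This gives a commutative algebra $N\in\operatorname{Ind}\mathcal K_{\mathbb R}$ with $C_2$-action, such that
$$\operatorname{map}(\mathbf 1,N\otimes X)=E\otimes X(\mathbb C).$$
Here $C_2$ acts trivially on $E$. Using the $t$-structure from Lemma 5.1, put
$$T(X)=\operatorname{map}(\mathbf 1,\tau_{\ge0}N\otimes X).$$
This functor is exact and lax symmetric monoidal, with values in spectra with $C_2$-action.

To compute it, let $N'$ be the corresponding localization of $\bigoplus_w\Sigma^{2w,w}MGL/\rho$. This object is connective. Realization gives a map $N'\to N$, which inverts $\tau$ on homotopy groups. The map is an isomorphism in nonnegative Chow degrees, and the homotopy of $N'$ vanishes in negative Chow degrees. So $N'\simeq\tau_{\ge0}N$ after forgetting the action.

It follows that $T(\mathbf 1)=\mathbf e$, with trivial action, and that each $T(S^{2w,w})$ is free over $\mathbf e$ on a class of degree zero. Checking on spheres shows that $T$ is a symmetric monoidal functor to perfect $\mathbf e$-modules with $C_2$-action, and that
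$$T(X)\otimes_{\mathbf e}E\simeq E\otimes X(\mathbb C).$$

Put $G(X)=T(X)\otimes_{\mathbf e}\mathbb F_2\in D^b(\mathbb F_2[C_2])$. The generator of $\pi_2\mathbf e$ is $\tau$ times a unit of $\pi_{**}N'$. So the underlying complex of $G(X)$ is the height $n$ fibre of $\bar X$. Let $\mathsf q$ be the prime consisting of those $X$ for which $G(X)$ is perfect over $\mathbb F_2[C_2]$.

**The relation $\mathsf r_{n-1}\rightsquigarrow\mathsf q$.** The ring $\mathbf e[C_2]$ is connective with local $\pi_0$. By the bar resolution, $T(X)$ is almost perfect over it. So $T(X)$ has a minimal cell structure, whose cells are counted by
$$T(X)\otimes_{\mathbf e[C_2]}\mathbb F_2=G(X)_{hC_2}.$$

If $G(X)$ is perfect, there are finitely many cells. Then $E\otimes X(\mathbb C)$ is perfect over $E[C_2]$, and both sides of (2) vanish. The unital map $E^{tC_2}\to E_n^{tC_2}$ shows that $K(n-1)_*E^{tC_2}\ne0$. Hence $K(n-1)_*X(\mathbb R)=0$.

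**Locating $\mathsf q$.** Clearly $\mathsf q\rightsquigarrow\mathsf a_n$, so $\mathsf q\notin\operatorname{supp}A_{n+1}$. The map $G(\rho):\Sigma\mathbb F_2\to\mathbb F_2$ is zero, so $\mathsf q$ is not an $\mathsf r_j$.

The representation $G(\mathbf P_m)$ is $\mathbb F_2[y]/(y^m)$ with the action $y\mapsto[-1](y)$. This action is nontrivial for $m>2^n$. Thus $\mathsf q$ lies outside the support of $\mathrm{St}_1(\mathbf P_m)$, which contains every $\mathsf c_j$ and $\mathsf a_j$.

So $\mathsf q=\mathsf e_i$ for some $i\le n$, and $\mathsf r_{n-1}\rightsquigarrow\mathsf e_i\rightsquigarrow\mathsf e_n$. ∎

**Proposition 7.2.** *For finite $n$,*
$$\overline{\{\mathsf r_n\}}=\{\mathsf r_m:m\ge n\}\cup\overline{\{\mathsf c_{n+1}\}}\cup\overline{\{\mathsf e_{n+1}\}}.$$
*Also $\overline{\{\mathsf r_\infty\}}=\{\mathsf r_\infty,\mathsf c_\infty,\mathsf o\}$.*

*Proof.* We have shown the inclusions $\supseteq$, and the relations among the $\mathsf r_m$ are classical. For the first formula, it remains to exclude the deep points, $\mathsf w_n$ when $n\ge1$, and $\mathsf a_n$. The second formula then follows by intersecting over $n$.

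**Deep points.** The motivic quaternionic projective space $\mathbf{HP}^{m-1}$ is stably finite cellular [RSØ]. Its real points have the homotopy type of $\mathbb{CP}^{m-1}$. Put $Y=(\mathbf{HP}^{m-1}_+)^\vee$. Then $MGL_{**}Y$ is free on the powers of the second Chern class of the tautological bundle. So the fibre of $\bar Y$ at infinite height is $\Omega[y^2]/(y^{2m})$.

A deep $\varphi$ acts nontrivially on $y^2$, and hence on this fibre for large $m$. For large $h$, the support of $\mathrm{St}_h(Y)$ therefore misses $\varphi$. It contains $\mathsf r_0$, since the real realization has nonzero torsion-free homology.

**The point $\mathsf w_n$.** For $n\ge1$, the Atiyah–Hirzebruch spectral sequence for $K(n)_*\mathbb{RP}^{2^n}$ collapses for dimension reasons. Collapse is inherited by duals, sums, smash powers and retracts. So the support of $\mathrm{St}_1(\mathbf P_{2^n+1})$ contains $\mathsf r_n$. It misses $\mathsf w_n$, which acts nontrivially on $W_{2^n+1}$.

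**The point $\mathsf a_n$.** For $n=0$, use the cone of $1+\langle-1\rangle$. This map has real degree $0$ and complex degree $2$.

For $n\ge1$, put $m=2^n+1$. Let $L$ be the complement of the zero section of $\mathcal O(-2)$ on $\mathbb P^{m-1}$, and put $Y=(L_+)^\vee$. The height $n$ fibre of $\bar Y$ is the cone of multiplication by $[-2](y)$ on $\Omega[y]/(y^m)$. Its total homology has dimension $2m-2$. So the support of $\mathrm{Sm}_{2m}(Y)$ misses $\mathsf a_n$.

But $L(\mathbb R)\simeq\mathbb{RP}^{2^n}\sqcup\mathbb{RP}^{2^n}$ has mod $2$ homology of dimension $2m$. So $\mathrm{Sm}_{2m}(Y)(\mathbb R)$ has nonzero homology. By the same collapse, it has nonzero $K(n)$-homology. ∎

## 8. Proof of Theorem A

Let $X\ne0$. By Propositions 5.2 and 6.1, $a(X)$ and $e(X)$ are finite, and the support of $X$ is
$$\{\mathsf r_n:n\ge r\}\cup\{\mathsf c_n:n\ge c\}\cup\{\mathsf a_n:n\ge a\}\cup\{\mathsf e_i:i\ge e\}\cup Z.\tag{3}$$
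Here the first set is read as empty if $r=\infty$, and the second if $c=\infty$. We identify $Z$ with its image in $\mathcal S$, which loses no information by Proposition 4.3(a). The first assertion of the theorem now follows from (T1).

By Propositions 6.3 and 7.2, a set of the form (3), with $Z$ admissible, is closed under specialization exactly when (1) holds. It remains to show that it is then constructible.

By Proposition 4.3(a), $Z=Z(M)$ for some nonzero $M\in\mathcal L$. Lift $M$ to some $\operatorname{Perf}(A_n)$. By Lemma 5.1, the support of $|M|$ meets $\mathcal S$ in $Z$. It contains all but finitely many $\mathsf a_m$ and $\mathsf e_i$.

Each $\mathsf a_m$ or $\mathsf e_i$ is a constructible point, since it lies in a finite constructible set $\operatorname{supp}A_j\setminus\operatorname{supp}A_{j+1}$. The first two sets in (3) are also constructible. They are Boolean combinations of $\operatorname{supp}(\mathbf 1/\rho)$, $\operatorname{supp}A_0$, and supports of constant finite spectra.

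Hence (3) is constructible, and it is a support by (T1). ∎

## 9. Periodicity

We square self-maps when necessary to make their bidegrees even. For a self-map $f$ of $Y$, put
$$\operatorname{Inv}(f)=\operatorname{supp}Y\setminus\operatorname{supp}(\operatorname{cone}f).$$

Suppose $f$ is central. The triple $(f,f,0)$ is an endomorphism of the cofibre sequence of $f$. Comparing it with $f$ on a further factor $Y$ shows that $f\otimes\operatorname{cone}f$ is nilpotent. By (T3),
$$f\otimes C\text{ is nilpotent whenever }\operatorname{supp}C\cap\operatorname{Inv}(f)=\emptyset.\tag{4}$$

Call self-maps $g$ of $X$ and $f$ of $Y$ *compatible* if $g\otimes1-1\otimes f$ is nilpotent. If also $X\in\langle Y\rangle$, then $g$ is central by (T3), and $\operatorname{Inv}(g)=\operatorname{Inv}(f)\cap\operatorname{supp}X$.

**Lemma 9.1.** *Let $Y$ be killed by a power of $p$, and let $f$ be a central self-map of $Y$.*

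(a) *Each $X\in\langle Y\rangle$ has a self-map compatible with a power of $f$.*

(b) *Let $X$ be any object such that $W=\operatorname{Inv}(f)\cap\operatorname{supp}X$ is open in $\operatorname{supp}X$. Then $X$ has a central self-map $g$ with $\operatorname{Inv}(g)=W$.*

*Proof.* (a) This is the argument of [HS]. Let $g$ and $g'$ be self-maps of $X,X'\in\langle Y\rangle$, compatible with the same power of $f$. On $X^\vee\otimes X'$, the commuting maps $g^\vee\otimes1$ and $1\otimes g'$ differ by a nilpotent map, as one checks after tensoring with $Y$. Since $p$ is nilpotent, their $p^j$-th powers agree for large $j$. Thus these powers of $g$ and $g'$ commute with every map $X\to X'$.

They therefore descend to retracts and extend to cones. The extension is compatible with the corresponding power of $f$, because an endomorphism of a triangle that is nilpotent on two terms is nilpotent on the third. So the objects in question form a thick ideal containing $Y$.

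(b) The set $W$ is constructible, so $\operatorname{supp}X\setminus W=\operatorname{supp}C$ for some $C$. Let $L$ be the Verdier quotient by $\langle C\rangle$. Let $\xi$ be the fibre of $\mathbf 1\to Y^\vee\otimes Y$. Since $\xi\otimes Y=0$ and $LX\in\langle LY\rangle$, we have $L(\xi^{\otimes n}\otimes X)=0$ for some $n$. So the map
$$\iota:X\to X':=\operatorname{cone}(\xi^{\otimes n})\otimes X$$
has a retraction $q$ after applying $L$.

By (a), after replacing $f$ by a power, $X'$ has a self-map $f'$ compatible with $f$. We have $\operatorname{Inv}(f')=W$. The obstruction to lifting $q$ is a map from $X'$ to an object of $\langle C\rangle$. By (4), a power of $f'$ kills it. So $q\circ L(f')^j=Lq'$ for some $q':X'\to X$ of the appropriate degree.

Choose $l$ so that $j+l$ is a large power of $p$. Then $(f')^l\otimes C=0$, and $(f')^{j+l}\otimes1=1\otimes f^{j+l}$ on $X'\otimes Y$. Put $g=q'(f')^l\iota$. We obtain
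$$g\otimes C=0,\qquad L(g\otimes1)=L(1\otimes f^{j+l})\ \text{ on }L(X\otimes Y).$$
Hence $\operatorname{Inv}(g)=W$.

Finally, $\delta=g\otimes1-1\otimes g$ is nilpotent after applying $L$. So a power of $\delta$ factors through an object of $\langle C\rangle$. Since $\delta\otimes C=0$, a further power vanishes. ∎

### Proof of Theorem B

If $Y=0$, take the identity. Otherwise put $O=\operatorname{supp}X\setminus\operatorname{supp}Y$. This is a nonempty open subset of $\operatorname{supp}X$. It contains none of $\mathsf r_0,\mathsf c_0,\mathsf a_0$.

By Lemma 9.1(b) and (4), it suffices to find a central self-map $f$ of some $p$-power torsion object such that $\operatorname{Inv}(f)\cap\operatorname{supp}X$ is a nonempty open subset of $O$. By Lemma 5.1, we may construct $f$ in any $\operatorname{Perf}(A_n)$.

Let $v$ denote a central $v_n$-self-map of a classical type $n$ complex, regarded as a constant motivic spectrum.

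**Case 1: $O$ contains some $\mathsf r_m$.** It then contains $\mathsf r_n$ for $n=r(X)$, and this point is open in $\operatorname{supp}X$. Take $f=\rho^2v$, for which $\operatorname{Inv}(f)=\{\mathsf r_n\}$.

**Case 2: $O$ contains some $\mathsf c_m$ but no $\mathsf r_m$.** It contains $\mathsf c_n$ for $n=c(X)$, and necessarily $r(X)\ge n$. So $\mathsf c_n$ is open in $\operatorname{supp}X$. Take $f=v$ over $\mathbb C$, and $f=v\otimes\mathbf 1/\rho$ over $\mathbb R$. Since $v$ has positive Chow degree, $v\otimes A_0$ is nilpotent. Thus $\operatorname{Inv}(f)=\{\mathsf c_n\}$.

**Case 3: $O\subseteq\operatorname{supp}A_0$ and $O\not\subseteq\mathcal S$.** Let $n$ be the least height occurring in $O$. The set $O_n=O\setminus\operatorname{supp}A_{n+1}$ is open. If $\mathsf a_n\in O$, take $f=v_n$ on $A_n$. Then $\operatorname{Inv}(f)\cap\operatorname{supp}X=O_n$.

Otherwise $O_n=\{\mathsf e_i\}$. Embed $C_p$ in a finite quotient of $\mathbb S$. By the Evens–Venkov finiteness theorem, some class of positive even degree restricts nontrivially to $C_p$. By change of rings, there is such a class $z\in\pi_{**}A_n$. Take $f=v_nz$, for which $\operatorname{Inv}(f)=\{\mathsf e_i\}$.

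**Case 4: $O\subseteq\mathcal S$.** Apply Proposition 4.3(b) to the image of $X$ in $\mathcal L$, with $Z'=Z(X)\cap Z(Y)$. The resulting object $M$ and central self-map $f$ lift to $\operatorname{Perf}(A_n)$ for large $n$.

Both $M$ and $\operatorname{cone}f$ are nonzero. So their supports contain all but finitely many points of finite height. After increasing $n$, we have $\operatorname{Inv}(f)\subseteq\mathcal S$. Then
$$\operatorname{Inv}(f)=O\setminus\operatorname{supp}(\operatorname{cone}f),$$
which is nonempty and open in $O$. ∎

### Proof of Theorem C

If $r(X)\ge n$, then $\mathsf c_n$ is open in $\operatorname{supp}X$. Apply Lemma 9.1(b) to the map of Case 2. It gives a central self-map $g$ of $X$ with $\operatorname{Inv}(g)=\{\mathsf c_n\}$. By (4), its complex realization is a $v_n$-self-map.

Otherwise $k=\mathbb R$ and $r(X)=n-1$. Suppose $f:\Sigma^{s,w}X\to X$ realizes to a $v_n$-self-map, so that $s>0$. We may take $s$ and $w$ even.

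The $MGL$-homology of $(X^\vee\otimes X)_{\mathbb C}$ is bounded below in Chow degree. Since $MU\otimes f(\mathbb C)$ is not nilpotent,
$$s\ge2w.\tag{5}$$

The cone of $f$ has $c\ge n+1$, and hence $r\ge n$. So $f(\mathbb R)$, which has degree $s-w$, is a $K(n-1)$-equivalence. If $n=1$, this forces $s=w$ and contradicts (5).

Let $n\ge2$ and put $j=(s-w)/(2^n-2)$. We show that $w=2^nj$. This is the degree relation satisfied by the equivariant self-maps of [BHLM, Example 9.6]; we need it for arbitrary $f$.

Let $E=E_n$, and trivialize its periodicity so that $v_{n-1}$ becomes the deformation parameter $u_{n-1}$. Put
$$B=E^0(BC_2)=E_0[[y]]/[2](y),\qquad \Lambda=(\pi_0\oplus\pi_1)(E\otimes X(\mathbb C))^{hC_2}.$$
The $B$-module $\Lambda$ is finitely generated, by induction on cells. Since $E\otimes f(\mathbb C)$ is an equivalence, $f$ and the Thom isomorphism induce a $B$-linear automorphism $\alpha$ of $\Lambda$. By (2),
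$$\Lambda[y^{-1}]=B[y^{-1}]\otimes_{E_0}(E_0\oplus E_1)X(\mathbb R).$$
On this module $f(\mathbb R)$ acts as $y^{w/2}\alpha$, because $y^{w/2}$ is the Euler class of $w$ copies of the sign representation.

Reduce modulo $(2,u_1,\dots,u_{n-2})$, and choose a nonzero root $y$ of $[2](y)$ in a finite extension $K$ of the resulting Laurent series field in $u_{n-1}$. The Newton polygon gives
$$|y|^{2^{n-1}}=|u_{n-1}|<1.$$

The comodule $v_{n-1}^{-1}BP_*X(\mathbb R)/(2,\dots,v_{n-2})$ is a vector bundle of some rank $d>0$ on the height $n-1$ stratum. Its fibre over $K$ is $\Lambda\otimes_BK$. The determinant of $f(\mathbb R)$ on it is a nonzero invariant of degree $d(s-w)$, so it equals $v_{n-1}^{dj}$.

On the other hand, $\alpha$ preserves the lattice spanned by $\Lambda$, and so does $\alpha^{-1}$. Hence $|\det\alpha|=1$. Therefore
$$|u_{n-1}|^{dj}=|y|^{dw/2}=|u_{n-1}|^{dw/2^n}.$$
So $w=2^nj$ and $s=(2^{n+1}-2)j$. Then $j>0$ and $s-2w=-2j<0$, contradicting (5). ∎
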